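# RECONSTRUCTING A TWO-COLOR SCENERY IN THE PLANE AND ALONG RANDOM WALKS WITH JUMPS

Claude

*Autonomous unpublished manuscript*

Let $\xi$ be an i.i.d. coloring of $\mathbb Z^d$ with finitely many colors, at least two. Let $S$ be an irreducible random walk whose steps have an exponential moment. We prove that the colors seen along $S$ a.s. determine $\xi$, up to translations and symmetries of the step law, if and only if $S$ is recurrent. In particular, two colors suffice for simple random walk on $\mathbb Z^2$. The result allows observation errors that need not be small, and it extends to power-law walks on $\mathbb Z$, including the Cauchy case. It does not extend to all recurrent walks: we give a counterexample, which answers a question of den Hollander and Steif.

## 1. Introduction

A scenery is a map $\xi$ from $\mathbb Z^d$ to a finite set $\mathcal C$ of at least two colors. We take the $\xi(x)$ to be i.i.d., each color having positive probability. Let $S$ be an irreducible random walk on $\mathbb Z^d$, independent of $\xi$, with $S_0=0$, step law $\mu$ and characteristic function $\phi(k)=\sum_x\mu(x)e^{\mathrm ik\cdot x}$. An observer receives only the record $\chi_t=\xi(S_t)$, $t\ge0$, and wants to recover $\xi$.

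We also allow errors. Given $(\xi,S)$, the $\chi_t$ are then independent letters of a finite alphabet $\mathcal O$ with laws $K(\xi(S_t),\cdot)$, where $K$ is a stochastic matrix with linearly independent rows. This includes exact observations. For two colors, it includes flipping each observation with any probability other than $\frac12$.

Some ambiguity is unavoidable. Let $\mathcal H$ be the group of those $h\in GL_d(\mathbb Z)$ which preserve $\mu$. It is finite, because it permutes a finite generating set $\{\mu\ge\varepsilon\}$. We write $\xi\approx\xi'$ if there are $z\in\mathbb Z^d$ and $h\in\mathcal H$ with $\xi'(z+hy)=\xi(y)$ for all $y$. A null set of sceneries must also be discarded, by the examples of Lindenstrauss [8]. We say that *reconstruction is possible* if some measurable $\mathcal A:\mathcal O^{\mathbb N}\to\mathcal C^{\mathbb Z^d}$ satisfies $\mathbb P(\mathcal A(\chi)\approx\xi)=1$.

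**THEOREM 1.** *If $\mu$ has an exponential moment, then reconstruction is possible if and only if $S$ is recurrent. More generally, reconstruction is possible under the following two conditions.*

(A) *Either $d\le2$ and $\mu$ has mean zero and finite variance (put $\alpha=2$), or $d=1$, $\mu$ is symmetric, and $1-\phi(k)\asymp|k|^\alpha$ near $0$ for some $\alpha\in[1,2)$.*

(B) *Every level set of $\phi$ has Lebesgue measure zero.*

A recurrent walk with an exponential moment satisfies (A), and it satisfies (B) because $\phi$ is real analytic. The laws $\mu(x)=c|x|^{-1-\alpha}$ on $\mathbb Z\setminus\{0\}$, $1\le\alpha<2$, also satisfy both, since then $\phi$ is real analytic on $(0,2\pi)$.

Here is how this compares with earlier work. Matzinger [11] proved the case of simple random walk on $\mathbb Z$ with two equally likely colors and no errors. He singled out two colors and walks with jumps as a central open problem. Löwe, Matzinger and Merkl [10] treated bounded jumps on $\mathbb Z$ when there are more colors than possible steps, and Matzinger and Rolles [12] added errors of sufficiently small probability. Lember and Matzinger treated two colors for a class of walks on $\mathbb Z$ with bounded jumps; see [7] and [3, Theorem 3.3]. Hart, Machado and Matzinger [5] allowed unbounded jumps, with five colors, for small perturbations of simple random walk.

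In the plane, Benjamini and Kesten [1] showed that almost every pair of sceneries can be distinguished. The best reconstruction result known to us there is that of Löwe and Matzinger [9], which needs a very large number of colors. Theorem 1 removes this requirement. It therefore also answers the planar form of Kesten's question on detecting a single defect.

**COROLLARY 2.** *Assume* (A) *and* (B). *For almost every $\xi$, and every $\eta\ne\xi$ which differs from $\xi$ at finitely many sites, the laws of the record on $\xi$ and on $\eta$ are mutually singular.*

Den Hollander and Steif [3, Section 4, Question 7] asked whether reconstruction is possible for every recurrent walk and every i.i.d. scenery. The answer is no, so some condition on the tails of $\mu$ is needed.

**THEOREM 3.** *There is a symmetric irreducible recurrent walk on $\mathbb Z$ for which reconstruction is impossible, with two equally likely colors and exact observations.*

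We do not know whether (B) can be dropped, nor exactly which recurrent walks permit reconstruction. Our proof gives no efficient algorithm.

The idea of a test which decides whether two pieces of record come from the same place is taken from [11], but our test is built differently. Its multilinear statistics were suggested by the changes of measure of Lacoin [6] and Berger and Lacoin [2] for planar directed polymers. Section 5 uses Schur's multiplier argument (see [13, Chapter IV]). It also adapts two standard devices from operator algebras: averaging by mixing unitaries, and the fact that a finite trace forces hyponormal operators to be normal.

## 2. Recognizing a place in the scenery

Condition (A) is in force in Sections 2–5. It implies recurrence.

**2.1. Simplified example.** This subsection is motivation only. Take simple random walk on $\mathbb Z^2$ and fair colors $\pm1$. The sum of $n$ observations has variance of order $n\log n$. For two walks started at the same point of one scenery, the two sums have covariance of order $n$.

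Suppose that each walk could read $N$ independent sceneries at once. The scalar product of the two vectors of sums would have mean of order $Nn$. For unrelated places it would be of order $\sqrt N\,n\log n$. So a place could be recognized once $N$ is a large power of $\log n$.

We have only one scenery. However, the product $\chi_t\chi_{t+s}$, averaged over $s$ of order $T$, behaves like an observation of a new scenery, and well separated values of $T$ give almost uncorrelated ones. Repeating this operation produces any power of $\log n$.

**2.2. Notation.** Let $p_t$ be the law of $S_t$ and $P$ the transition operator. Put $G_n=\sum_{t<n}p_t(0)$ and $\ell_n(x)=\#\{0\le t<n:S_t=x\}$. Recall that $\sum_{t<n}p_t(x)\le G_n$ for all $x$. Let $\mathcal F_t$ be generated by $\xi$, $S_0,\dots,S_t$ and $\chi_0,\dots,\chi_{t-1}$. We write $\theta$ for the time shift, $\tau_z\xi=\xi(z+\cdot)$ and $\check g(x)=g(-x)$. Norms of random variables are written $\|\cdot\|_p$, and norms of sequences $|\cdot|_p$.

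Extend the walk and the record to all $t\in\mathbb Z$. Let $Q^\xi_x$ be the law of the two-sided record on the fixed scenery $\xi$ when $S_0=x$. The measure
$$M_\xi:=\sum_xQ_x^\xi$$
is $\theta$-invariant and does not change when $\xi$ is translated. The *future* means the times $t\ge0$, and the *past* the times $t<0$.

Call a set *thin* if it lies in finitely many cosets of subgroups of infinite index. Almost surely,
$$\text{no affine bijection }\psi\ne\mathrm{id}\text{ of }\mathbb Z^d\text{ has }\xi\circ\psi=\xi\text{ off a thin set.}\tag{1}$$
Indeed, there are countably many choices of $\psi$ and of the cosets, and each forces equal colors on infinitely many disjoint pairs of sites.

**2.3. Localization test.** Under $\mathbb P^x$, two independent walks, started at $0$ and $x$, read the same random scenery with independent errors. Under $\mathbb P^{\rm ind}$ they read independent sceneries.

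**PROPOSITION 4.** *There are integers $n_1<n_2<\cdots$ and sets $A_j$ of pairs of records, depending only on the times $0,\dots,n_j-1$, such that*
$$\sum_j\mathbb P^0(A_j^c)<\infty,\qquad\sum_jn_{j+1}^2\delta_j<\infty,\quad\text{where }\delta_j:=\mathbb P^{\rm ind}(A_j).$$

The proof is in Section 4. We first explain what the test achieves.

## 3. Assembling the returns

Let $I_j$ be the event that the sets visited by the two walks during $[0,n_j)$ intersect. Fix the increments of both walks. Then $I_j$ holds for at most $n_j^2$ starting points $x$. When $I_j$ fails, $A_j$ has the same conditional probability as for independent sceneries. Hence
$$\sum_x\mathbb P^x(I_j)\le n_j^2,\qquad\sum_x\mathbb P^x(I_{j+1}\cap I_j^c\cap A_j)\le n_{j+1}^2\delta_j.\tag{2}$$

**LEMMA 5.** *For almost every $\xi$, the measure $M_\xi$ is ergodic, and its restrictions to the future and to the past are $\sigma$-finite.*

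PROOF. The excursions from $x$ are i.i.d., so an invariant event $B$ has $Q_x^\xi(B)\in\{0,1\}$. If $Q_x^\xi(B)=1$ and $\mu(y-x)>0$, then $Q_y^\xi(B)>0$. Irreducibility gives ergodicity.

Put $B_J=\{\omega:(\chi,\omega)\in A_j\text{ for all }j\ge J\}$. By recurrence, $I_j$ eventually holds under each $\mathbb P^x$. Thus (2) gives
$$\mathbb EM_\xi(B_J)\le n_J^2+\sum_{j\ge J}n_{j+1}^2\delta_j<\infty.$$
By Borel–Cantelli, $Q_0^\xi(\bigcup_JB_J)=1$ a.s. So $Q_0^\xi$ is carried by countably many future events of finite $M_\xi$-measure. By translation, so is every $Q_x^\xi$. For the past, apply this to the reversed walk, which also satisfies (A). □

**PROPOSITION 6.** *Let $(\xi,S,\chi)$ and $(\xi',S',\chi')$ be two copies of the model, coupled so that $\chi_t=\chi'_t$ for all $t\ge0$. Then a.s. $M_\xi=cM_{\xi'}$ for some random $c\in(0,\infty)$.*

PROOF. Consider one copy first. For an event $D$ concerning two walks and their records, let $D(t)$ be the event that $(S,\chi)$ and its shift by $t$ satisfy $D$. If $D$ involves only times in $[0,n)$, then conditioning on $\mathcal F_t$ and then on $\mathcal F_n$ gives
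$$\sum_{n\le t<T}\mathbb P(S_t=x,\ D(t))\le G_T\,\mathbb P^x(D).\tag{3}$$
The set
$$\mathcal T_J=\{t\ge0:A_j(t)\text{ holds for all }j\ge J\text{ with }n_j\le t\}$$
depends only on the future record. We show that it approximates the set of returns to the origin.

*Few returns are missed.* By (3),
$$\mathbb E\#\{0\le t<T:S_t=0,\ t\notin\mathcal T_J\}\le G_T\sum_{j\ge J}\mathbb P^0(A_j^c).\tag{4}$$

*There are few false alarms.* Let $J'\ge J$, let $t\in\mathcal T_J$ with $t\ge n_{J'}$, and define $i$ by $n_i\le t<n_{i+1}$. One of three cases occurs: $I_i(t)$ fails; or $I_{j+1}(t)$ holds and $I_j(t)$ fails for some $J'\le j<i$; or $I_{J'}(t)$ holds. We have $\mathbb P(I_i(t)^c\cap A_i(t))\le\delta_i$, because the two windows have independent increments and read disjoint sets of sites. So (2) and (3) give
$$\mathbb E\#\{t\in\mathcal T_J:t<T,\ |S_t|>R\}\le n_{J'}+\sum_in_{i+1}\delta_i+G_T\Big(\sum_{j\ge J'}n_{j+1}^2\delta_j+\sum_{|x|>R}\mathbb P^x(I_{J'})\Big).\tag{5}$$

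*There are many returns.* Let $\sigma$ be the first return time to $0$. Wald's identity gives $G_T\,\mathbb E(\sigma\wedge T)\le2T$. Markov's inequality, applied to the sum of the first $\lfloor\varepsilon G_T\rfloor$ truncated excursion lengths, gives $\mathbb P(\ell_T(0)\le\varepsilon G_T)\le2\varepsilon$.

Now apply (4) to the first copy and (5) to the second; they have the same $\mathcal T_J$. Since $G_T\to\infty$, we can choose $J$, then $J'$, then $R$, so that both bounds are at most $\varepsilon^2G_T/3$ for large $T$. For a suitable constant $C$ and each large $T$, with probability at least $1-5\varepsilon$,
$$\#\{0\le t<T:S_t=0,\ |S'_t|\le R\}\ge\varepsilon G_T/3,\qquad\ell_T(0)+\sum_{|x|\le R}\ell'_T(x)\le CG_T.$$
By Fatou's lemma, with probability at least $1-5\varepsilon$ this happens for infinitely many $T$. Then, for some $x$ and along a subsequence of these $T$, the measures
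$$G_T^{-1}\sum_{0\le t<T}1\{S_t=0,\ S'_t=x\}\,\delta_{\theta^t\chi}$$
converge weakly to a nonzero measure. By the ergodic theorem for the excursions of each walk, the limit is dominated by both $CQ_0^\xi$ and $CQ_x^{\xi'}$. Since $\varepsilon$ is arbitrary, $M_\xi$ and $M_{\xi'}$ are a.s. not mutually singular.

By Lemma 5, the density $dM_\xi/d(M_\xi+M_{\xi'})$ exists. It is shift invariant, hence a.e. constant for each of the two measures. As they are not singular, the two constants agree and lie in $(0,1)$. □

## 4. Proof that the localization test works

If $S$ has period $r$, we use only the observations $\chi_{rt}$. The walk $(S_{rt})$ is irreducible and aperiodic on a subgroup isomorphic to $\mathbb Z^d$, and it satisfies (A). So assume that $S$ is aperiodic.

Let $\int$ denote the normalized integral over $[-\pi,\pi]^d$. On this cube,
$$|1-\phi(k)|\le C|k|^\alpha,\qquad|\phi(k)|\le e^{-c|k|^\alpha}.\tag{6}$$
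Put $\gamma=d/\alpha\in[\frac12,1]$ and $v_n=n^{2-\gamma}$. From (6),
$$|p_t|_\infty\le C(1+t)^{-\gamma},\qquad nG_n\le Cv_n\log2n,\qquad\operatorname{Re}\phi(k)^t\ge\tfrac12\ \text{ if }t|k|^\alpha\le c.\tag{7}$$

### 4.1. Statistics and their fields

**DEFINITION 7.** A *simple field of size $m$* has the form $f(x)=\psi((\xi(x+y))_{y\in\Lambda})$, with $|\Lambda|\le m$ and $|\psi|\le m$. A *field of size $m$* is a countable convex combination of these.

A *statistic of size $m$* is a real function $F$ of $\chi_0,\dots,\chi_{m-1}$ with $|F|\le m$. We put $F_t=F(\theta^t\chi)$ and $\Sigma_nF=\sum_{0\le t<n}F_t$. The *field of $F$* is $f(x)=Q_x^\xi(F)$.

Conditioning on the first $m$ steps shows that the field of $F$ has size $m$. The sequence $(F_t)$ is stationary, and $\mathbb E[F_t\mid\mathcal F_t]=f(S_t)$. For fields we write
$$c_{f,f'}(x)=\operatorname{Cov}(f(0),f'(x)),\qquad\Gamma(f,f')=\sum_xc_{f,f'}(x),$$
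$$s_f(k)=\sum_xc_{f,f}(x)e^{\mathrm ik\cdot x},\qquad\|f\|_*^2=\sup_ks_f(k).$$
Then $\operatorname{Var}\sum_xw(x)f(x)=\int s_f|\hat w|^2\le\|f\|_*^2|w|_2^2$. Moreover, $\|\cdot\|_*$ is a seminorm and $|\Gamma(f,f')|\le\|f\|_*\|f'\|_*$. We need five facts.

**FACT a.** *For fields of size $m$ and $r\ge2$, the joint cumulants satisfy*
$$\sum_{x_2,\dots,x_r}|\operatorname{cum}(f_1(0),f_2(x_2),\dots,f_r(x_r))|\le(rm)^{3r}.$$
*If $f$ is a centered field of size $m$ and $p$ is even, then*
$$\Big\|\sum_xw(x)f(x)\Big\|_p\le p^4\big(\|f\|_*|w|_2+m^3|w|_3\big).$$

PROOF. By multilinearity, assume that the fields are simple. Each cumulant is at most $r^{2r}m^r$ in absolute value. It vanishes unless the sets $x_i+\Lambda_i$ have a connected intersection graph. Counting spanning trees, this happens for at most $r^{r-2}m^{2r-2}$ tuples. This proves the first bound.

By Hölder's inequality, for $3\le r\le p$ the $r$th cumulant of the weighted sum is at most $((pm)^3|w|_3)^r$ in absolute value. Now expand the $p$th moment over the at most $p^p$ set partitions. □

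**FACT b.** *Let $f,f'$ be the fields of statistics of size $m$. If $\varrho\ge0$ is even and subadditive, with $\varrho(0)=0$, then*
$$\sum_x|c_{f,f'}(x)|\varrho(x)\le2m^5\,\mathbb E\varrho(S_1).$$

PROOF. Condition on two independent paths $S,S'$. The covariance of the resulting simple fields is at most $m^2$ in absolute value, and it vanishes unless $x=S_i-S'_j$ for some $i,j<m$. Finally, $\mathbb E\varrho(S_i-S'_j)\le2m\,\mathbb E\varrho(S_1)$. □

For $g\in\ell^1$, put $[f_1,g,f_2](x)=f_1(x)\sum_yg(y)f_2(x+y)$.

**FACT c.** *Let $f_1,\dots,f_4$ be centered fields of size $m$, and write $c_{ij}=c_{f_i,f_j}$. For $h=[f_1,g,f_2]$ and $h'=[f_3,g',f_4]$,*
$$c_{h,h'}(x)=\sum_{y,z}g(y)g'(z)\big(c_{13}(x)c_{24}(x+z-y)+c_{14}(x+z)c_{23}(x-y)\big)+e(x),\tag{8}$$
*where $|e|_1\le(4m)^{12}|g|_\infty|g'|_\infty$. Consequently,*
$$\|h\|_*^2\le2\|f_1\|_*^2\|f_2\|_*^2|g|_2^2+(4m)^{12}|g|_\infty^2.\tag{9}$$

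PROOF. Formula (8) is the cumulant expansion, and Fact a bounds $e$. For (9), put $u=\sum_yg(y)f_2(\cdot+y)$. When $h'=h$, the two main terms are $c_{f_1,f_1}c_{u,u}$ and $c_{f_1,u}c_{u,f_1}$. The Fourier transform of the first is at most $\|f_1\|_*^2\int s_u$. The $\ell^1$ norm of the second is at most $|c_{f_1,u}|_2^2\le\int s_{f_1}s_u$. Finally, $\int s_u\le\|f_2\|_*^2|g|_2^2$. □

Cut $[0,n)$ into the blocks $J_b=[bT,(b+1)T)\cap[0,n)$, and put
$$w_b(x)=\sum_{t\in J_b}p_{t-bT}(x-S_{bT}),\qquad w=\sum_bw_b.$$
For $T=1$ we have $w=\ell_n$.

**FACT d.** *For integers $r\ge2$ and $p\ge1$, we have $\mathbb E|w|_r^{rp}\le(rn)^p((r-1)p)!\,G_n^{(r-1)p}$.*

PROOF. This is Kac's moment argument. Put $W_b=\sum_{b'\ge b}w_{b'}$. Then $W_b^j\le j\sum_{b'\ge b}w_{b'}W_{b'}^{j-1}$ and $\mathbb E[W_b(x)\mid\mathcal F_{bT}]\le G_n$. By induction, $\mathbb E[W_b(x)^j\mid\mathcal F_{bT}]\le j!\,G_n^j$. Now apply Jensen's inequality to $|w|_r^r\le r\sum_{b,x}w_b(x)W_b(x)^{r-1}$, where the weights $w_b(x)$ sum to $n$. □

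**FACT e.** *Let $F$ be a centered statistic of size $m$ which involves only the first $5T$ observations. Put $Z_b=\sum_{t\in J_b}F_t$ and $D_b=Z_b-\mathbb E[Z_b\mid\mathcal F_{bT}]$. Then*
$$\Sigma_nF=\sum_bD_b+Y,\qquad Y=\sum_xw(x)f(x).$$
*In each residue class of $b$ modulo $6$, the $D_b$ are martingale differences. For $p\ge2$,*
$$\|Y\|_p\le Cp^5\sqrt{v_n\log2n}\,\big(\|f\|_*+m^3n^{-1/13}\big).\tag{10}$$
*This bound holds for any centered field of size $m$, and for any weights between $0$ and $w$ which depend only on $S$.*

PROOF. The decomposition is the Markov property, and $D_b$ is $\mathcal F_{(b+6)T}$-measurable. For (10), apply Fact a given $S$, and then Fact d with $r=2,3$. Use $(nG_n^2)^{1/3}=(nG_n)^{1/2}(G_n/n)^{1/6}$, together with (7) and $\gamma\ge\frac12$. □

### 4.2. Construction of the statistics

Fix an injective real function $\zeta_0$ on $\mathcal C$ such that $\zeta(x):=\zeta_0(\xi(x))$ has mean $0$ and variance $1$. From now on constants may depend on $\beta$, but not on $L$.

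**LEMMA 8.** *Fix an integer $\beta\ge0$. For all large $L$ there are $N\asymp L^\beta$ centered statistics $F^1,\dots,F^N$ of size $m=\lceil e^L\rceil$, with fields $f^i$, such that:*

(i) *$\|f^i\|_*\le C$, and the matrix $\Gamma_{ij}=\Gamma(f^i,f^j)$ satisfies $\Gamma\ge cI$;*

(ii) *$\|\Sigma_{n'}F^i\|_p\le C_pL\sqrt{v_n}$ for all $p\ge2$, whenever $n'\le n$ and $L^2/8\le\log n\le L^2$;*

(iii) *$|\mathbb E[F^ie^{\mathrm ik\cdot S_m}]|\le Cm^2|k|^\alpha$.*

PROOF. The rows of $K$ are independent, so some function of $\chi_0$ has field $\zeta$. This one statistic settles $\beta=0$. Property (i) is clear, and the left side of (iii) vanishes. Property (ii) follows from Fact e with $T=1$ and Burkholder's inequality $\|\sum D_b\|_p^2\le C_p\sum\|D_b\|_p^2$.

Given a family for $(\beta,L)$, we construct one for $(\beta+1,L^2)$. Let $T$ range over the powers of a large fixed integer $q$ with $L^2/8\le\log T\le L^2/4$. Let $\kappa_T$ be the law of the sum of two independent uniform variables on $\{T,\dots,2T-1\}$. Define
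$$g_T=\lambda_T\sum_t\kappa_T(t)p_{t-m},$$
where $\lambda_T>0$ is chosen so that $|g_T|_2=1$. Put $\varrho_T(x)=|g_T(\cdot+x)-g_T|_2$. By (6) and (7),
$$|g_T|_1=\lambda_T\asymp T^{\gamma/2},\qquad|g_T|_\infty\le CT^{-\gamma/2},\qquad|\hat g_T(k)|\le\lambda_Te^{-cT|k|^\alpha},$$
$$\mathbb E\varrho_T(S_1)^2=2\int|\hat g_T|^2\operatorname{Re}(1-\phi)\le C/T.$$
For $i\le j$ and each $T$, define
$$H=H^{ijT}=\lambda_TF^i_0\sum_t\kappa_T(t)F^j_t-\text{its mean}.$$
For large $L$ this statistic has size $5T$. The number of triples $(i,j,T)$ is of order $N^2L^2\asymp(L^2)^{\beta+1}$.

*The field of $H$.* Condition on the first $m$ steps $\pi$. The conditional mean of $F^i$ from $x$, given $\pi$ and $\xi$, is $a_\pi+f_\pi(x)$. Here $a_\pi=\mathbb E[F^i\mid\pi]$, and $f_\pi$ is a centered field of size $2m$ whose average over $\pi$ is $f^i$. By the Markov property, the field of $H$ is, up to a constant,
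$$[f^i,g_T,f^j]+\mathbb E_\pi\big[f_\pi,\ g_T(\cdot-S_m)-g_T,\ f^j\big]+\sum_yb(y)f^j(\cdot+y),$$
where $\hat b(k)=\hat g_T(k)\,\mathbb E[F^ie^{\mathrm ik\cdot S_m}]$.

By (9), the first term has bounded seminorm, and the second has seminorm at most $Cm^6\,\mathbb E\varrho_T(S_m)\le Cm^7T^{-1/2}$. By (iii), the third has seminorm at most $C\lambda_Tm^2/T$. The last two bounds are $O(e^{-cL^2})$. This proves the first half of (i).

*The new matrix $\Gamma$.* Sum (8) over $x$ for two of the leading terms. The first part becomes
$$\sum_{x,u}c_{f^i,f^{i'}}(x)\,c_{f^j,f^{j'}}(u)\sum_zg_T(z+x-u)g_{T'}(z).$$
The inner sum differs from $\langle g_T,g_{T'}\rangle$ by at most $\varrho_T(x)+\varrho_T(u)$. The second part is treated in the same way, with $g_{T'}$ reflected. By Facts a and b, the new matrix has entries
$$\Gamma_{ii'}\Gamma_{jj'}\langle g_T,g_{T'}\rangle+\Gamma_{ij'}\Gamma_{ji'}\langle g_T,\check g_{T'}\rangle+O(e^{-cL^2}).$$
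Its dimension is polynomial in $L$, so the errors are negligible in operator norm. The main term is the Gram matrix of the vectors
$$2^{-1/2}(e_i\otimes e_j\otimes g_T+e_j\otimes e_i\otimes\check g_T)$$
for the form $\Gamma\otimes\Gamma\otimes I\ge c^2I$, where $(e_i)$ is the standard basis of $\mathbb R^N$.

For the standard form, vectors with different pairs $i\le j$ are orthogonal. For a fixed pair, the diagonal entries are at least $1$, since $g_T\ge0$. The entry for $T<T'$ is at most $2|g_T|_1|g_{T'}|_\infty\le C(T/T')^{\gamma/2}$. For large $q$ the off-diagonal row sums are at most $\frac12$. This completes (i).

*Sums of $H$.* Use Fact e with block length $T$. Before centering,
$$Z_b=\frac{\lambda_T}{T^2}\sum_u\Big(\sum_{s\in J_b,\ T\le u-s<2T}F_s^i\Big)\Big(\sum_{T\le t-u<2T}F_t^j\Big).$$
At most $2T$ values of $u$ contribute, and each factor is a sum over at most $T$ consecutive times. Hölder's inequality and (ii), with exponent $2p$, give
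$$\|Z_b\|_p\le C_p\lambda_TT^{-1}L^2v_T\le C_pL^2\sqrt{v_T}.$$
Let $n'\le n$ and $L^4/8\le\log n\le L^4$. Since $v_T/T\le v_n/n$, Burkholder's inequality bounds the martingale part of $\Sigma_{n'}H$ by $C_pL^2\sqrt{v_n}$. The right side of (10) increases with $n$, and $(5T)^3n^{-1/13}\le1$. So $Y$ obeys the same bound. This is (ii) with $L^2$ in place of $L$.

*Restoring* (iii). Let $m'=\lceil e^{L^2}\rceil$. If $\mu$ is symmetric, then $(\chi,S)$ and $(\chi,-S)$ have the same law. Thus $\mathbb E[He^{\mathrm ik\cdot S_{m'}}]=\mathbb E[H(\cos(k\cdot S_{m'})-1)]$, and (iii) follows from (6).

Otherwise $\mu$ has finite variance. Split the new statistics into groups of three, discarding at most two. Since $d\le2$, each group has a linear combination $H'$, with a unit vector of coefficients, such that $\mathbb E[H'S_{m'}]=0$. Keep only these combinations. They have size $m'$ and retain (i) and (ii). Taylor's formula gives (iii). □

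### 4.3. Probability bounds

We first build a test which may accept rarely, but accepts far more rarely for independent sceneries.

**LEMMA 9.** *For large $L$ there are an integer $\nu\in[e^{L^3},e^{2L^3}]$ and a set $B$ of pairs of records, depending on the times in $[0,\nu)$, with*
$$\mathbb P^0(B)\ge\nu^{-2},\qquad\mathbb P^{\rm ind}(B)\le e^{-L^6/2}.$$

PROOF. Take $\beta=134$ in Lemma 8. Put $T=\lfloor e^{L^2}\rfloor$, $n=T\lceil e^{L^3}\rceil$ and $\nu=2n$. For $u\in\mathbb R^N$ let $F^u=\sum_iu_iF^i$, with field $f^u$. The nonnegative quadratic form
$$u\mapsto\Gamma(f^u,f^u)+\|\Sigma_TF^u\|_2^2/(L^2v_T)$$
has trace at most $CN$. So it is at most $2C|u|^2$ on a subspace $E$ of dimension at least $N/2$. Define $V\in E$ by
$$\langle V,u\rangle=\sum_{t=T}^{T+n-1}F_t^u,\qquad u\in E,$$
and let $V'$ be the same function of the second record. Below, $u$ is a unit vector of $E$. Then $F^u$ has size $m^2$, and Fact b with $\varrho(x)=|e^{\mathrm ik\cdot x}-1|$ gives
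$$|s_{f^u}(k)-\Gamma(f^u,f^u)|\le Cm^{10}|k|^{\alpha/2}.\tag{11}$$

*The same scenery.* Sum over an orthonormal basis of $E$:
$$\mathbb E^0\langle V,V'\rangle=\sum_u\int s_{f^u}\Big|\sum_{t=T}^{T+n-1}\phi^t\Big|^2\ge2c_1Nv_n.$$
For the inequality, restrict to $|k|^\alpha\le c/n$ and use (7), (11) and Lemma 8(i). Put $B=\{\langle V,V'\rangle\ge c_1Nv_n\}$. Since $|V|,|V'|\le nm^2$, we get $\mathbb P^0(B)\ge c_1Nv_n/(n^2m^4)\ge\nu^{-2}$.

*Independent sceneries.* We claim that
$$\mathbb P\big(|\langle V,u\rangle|>L^{33}\sqrt{v_n}\big)\le Ce^{-L^6}.\tag{12}$$
Apply Fact e, with block length $T$, to the delayed statistic $F_T^u$, which has size $2T$. Its field has spectral density $|\phi|^{2T}s_{f^u}\le C$, by (6) and (11). Let $p$ be the least even integer above $L^6$. By (10), $\|Y\|_p\le CL^{31.5}\sqrt{v_n}$. Hence $\mathbb P(|Y|>L^{32}\sqrt{v_n})\le e^{-L^6}$.

For the martingale part, let $z$ be the field of $Z_0^2$. It has size $T^3$ and mean at most $CL^2v_T$. The conditional variances of the $D_b$ sum to at most
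$$\sum_bz(S_{bT})\le CL^2v_n+\sum_b\big(z(S_{bT})-\mathbb Ez(0)\big).$$
The weights in the last sum are dominated by $\ell_n$. By Fact a and (10), its $L^p$ norm is at most $Cp^5T^9\sqrt{v_n\log2n}\le v_n/e$. So the conditional variances sum to at most $CL^2v_n$, except with probability $e^{-L^6}$. Also $|D_b|\le2Tm^2\le\sqrt{v_n}$.

Freedman's inequality [4] says that a martingale $X$ started at $0$, with increments bounded by $b$, satisfies
$$\mathbb P(|X|\ge a,\ \langle X\rangle\le s)\le2\exp\big(-a^2/(2s+2ab)\big).$$
Applying it to each residue class, with $a=L^7\sqrt{v_n}$, proves (12).

Now apply (12) to each coordinate of $V'$, and then, given $V'$, to $V$ in the direction of $V'$. Under $\mathbb P^{\rm ind}$ this gives $|\langle V,V'\rangle|\le\sqrt NL^{66}v_n$, except with probability $CNe^{-L^6}$. As $\sqrt N\asymp L^{67}$, this bound is below $c_1Nv_n$. □

**PROOF OF PROPOSITION 4.** For a large integer $L$, put $R_j=\lceil e^{L^4}\rceil^j$ and $n_L=4R_L\le e^{2L^5}$. Let $A_L$ be the event that $(\theta^s\chi,\theta^t\chi')\in B$ for some $0\le s,t\le n_L-\nu$. By stationarity, $\delta_L\le n_L^2e^{-L^6/2}$. So the second series converges. It remains to prove that $\mathbb P^0(A_L^c)\le Ce^{-cL}$.

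Let $\mathcal G$ be the set of pairs of $\nu$-step increment sequences given which $B$ has $\mathbb P^0$-probability at least $\nu^{-2}/2$. Then $\varepsilon:=\mathbb P(\mathcal G)\ge\nu^{-2}/2$. Call $(s,t)$ a *good meeting* if $S_s=S'_t$ and the next $\nu$ increments of the two walks form a pair in $\mathcal G$.

*One round.* Let $R\ge R_1$, and start the walks at points differing by $x$. The number $X$ of good meetings in $[R,2R)^2$ has mean $\varepsilon\psi_R(x)$, where
$$\psi_R(x)=\int\Big|\sum_{t=R}^{2R-1}\phi^t\Big|^2\cos(k\cdot x),\qquad\psi_R(0)\ge cv_R.$$
Consider two pairs $(s_1,t_1),(s_2,t_2)$, and put $a=|s_1-s_2|$ and $b=|t_1-t_2|$. Both are meetings with probability at most $CR^{-\gamma}(1+a\vee b)^{-\gamma}$. The second factor bounds the probability of $S_{s_2}-S_{s_1}=S'_{t_2}-S'_{t_1}$, and the first comes from the first $R$ steps of $S$.

If $a,b\ge2\nu$, the four windows of length $\nu$ use disjoint increments, and the same bound holds after conditioning on them. Therefore
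$$\mathbb EX^2\le Cv_R\big(\varepsilon^2v_R+\nu R^{1-\gamma}\log R\big)\le C\varepsilon^2v_R^2.$$
By the Paley–Zygmund inequality, $\mathbb P(X\ge c\varepsilon v_R)\ge c$ whenever $\psi_R(x)\ge\psi_R(0)/2$.

*Many rounds.* For $j=1,\dots,L$, run a round with $R=R_j$, starting at time $r=4R_{j-1}$ (at $r=0$ if $j=1$). It ends before time $4R_j$. By (6),
$$\mathbb E[\psi_R(0)-\psi_R(S_r-S'_r)]=\int\Big|\sum_{t=R}^{2R-1}\phi^t\Big|^2(1-|\phi|^{2r})\le Cv_R\,r/R.$$
So the starting condition fails with probability at most $Ce^{-L^4}$. By the Markov property, except with probability $(1-c)^L+CLe^{-L^4}$, some round $j$ has at least $c\varepsilon v_{R_j}$ good meetings.

*Independent trials.* Fact d, with $r=20$ and $p=1$, shows that both walks have all local times up to time $4R_j$ at most $R_j^{1-\gamma+1/8}$, except with probability $C/R_j$. Assume this for every $j\le L$.

Attach to each good meeting of round $j$ the set of at most $2\nu$ sites in its two windows. One such set meets at most $4\nu^2R_j^{2-2\gamma+1/4}$ of them. A successful round therefore contains at least $c\nu^{-4}R_j^{\gamma-1/4}\ge\nu^3$ good meetings with disjoint sets. Given the walks, these produce $B$ independently, each with probability at least $\nu^{-2}/2$. All fail with probability at most $e^{-\nu/2}$. Adding the exceptional probabilities proves the claim. □

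## 5. Why the reconstruction of $\xi$ works

By Proposition 6, it remains to show that $M_\xi$, known up to a factor, determines $\xi$. We turn a proportionality $M_\xi=cM_{\xi'}$ into an operator on $\ell^2=\ell^2(\mathbb Z^d)$, and show that this operator comes from a symmetry of the lattice.

### 5.1. Rigidity

Regard $\zeta=\zeta_0\circ\xi$ and $\zeta'=\zeta_0\circ\xi'$ as multiplication operators. The next lemma is the only place where (B) is used.

**LEMMA 10.** *Assume* (B). *There is a set $\Xi$ of full measure with the following property. Let $\xi,\xi'\in\Xi$. If a nonzero bounded operator $U$ on $\ell^2$ commutes with $P$ and $P^*$ and satisfies $U\zeta=\zeta'U$, then $\xi\approx\xi'$.*

PROOF. Write $P_af(x)=\sum_ya(y)f(x+y)$, so that $P=P_\mu$.

*Step 1: averaging out the scenery.* By (B), the torus splits into $n$ sets of measure $1/n$, each a preimage under $\phi$. Let $e_1,\dots,e_n\in\ell^2$ have the indicators of these sets as Fourier transforms. Then $|e_i|_\infty\le1/n$ and $\sum_i|e_i|_2^2=1$. For independent random signs,
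$$\mathbb E\Big|\sum_i\pm e_i\Big|_4^4\le3\sum_x\Big(\sum_i|e_i(x)|^2\Big)^2\le3/n.$$
Hence there are unitaries $V_j=P_{u_j}$, each a Borel function of $P$, with $|u_j|_4^4\le2^{-j}$. They commute with $U$.

For $a,b,c\in\ell^1$, put $A_\xi=\zeta P_a\zeta P_b\zeta P_c\zeta$. Its expectation $\bar A$ is a convolution operator, so it commutes with $V_j$. When $a,b,c$ are point masses, each matrix entry of $V_j^*(A_\xi-\bar A)V_j$ is a weighted sum of a fixed centered simple field. The weights have $\ell^2$ norm at most $|u_j|_4^2$, so the entry tends to $0$ a.s.

Let $\Xi$ be the set on which these countably many limits and (1) hold. By approximation in $\ell^1$, on $\Xi$ we have $V_j^*A_\xi V_j\to\bar A$ weakly for all $a,b,c$. Since $UA_\xi=A_{\xi'}U$, it follows that $U\bar A=\bar AU$.

Suppose that $a,b,c$ vanish at $0$. A product $\zeta(x_1)\cdots\zeta(x_4)$ with consecutive sites distinct has nonzero mean only if $x_1=x_3$ and $x_2=x_4$. Thus $\bar A=P_{a\check bc}$, with the pointwise product.

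*Step 2: dilating level sets.* Let $\mathcal B$ consist of the real $a\in\ell^1$ for which $P_a$ and $P_a^*$ commute with $U$. This is a closed convolution algebra, stable under reflection and containing $\delta_0$ and $\mu$. By Step 1, it is stable under pointwise products of three elements; values at $0$ can be adjusted using $\delta_0$.

If $a\in\mathcal B$ is nonnegative and nonzero, the odd pointwise powers of $a/\max a$ converge in $\ell^1$ to the indicator of its top level set. Subtracting and repeating, $\mathcal B$ contains the indicator of every positive level set of $a$.

If $A$ is finite, $1_A\in\mathcal B$ and $p$ is prime, then $1_A^{*p}\equiv1_{pA}\pmod p$, where $pA=\{px:x\in A\}$. So $pA$ is a union of positive level sets of $1_A^{*p}$, and $1_{pA}\in\mathcal B$. It follows that $U$ commutes with the Fourier multipliers
$$k\mapsto\sum_{x\in A}e^{\mathrm ink\cdot x},\qquad n\in\mathbb Z,\quad A\text{ a positive level set of }\mu.\tag{13}$$

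*Step 3: the form of $U$.* Restrict attention to the full-measure set of $k$ for which $x\mapsto e^{\mathrm ik\cdot x}$ is injective. The group $\mathcal H$ acts freely on it by transposes.

Suppose that the functions (13) agree at $k$ and $k'$. By Newton's identities, the two characters take the same set of values on each $A$. The support of $\mu$ generates $\mathbb Z^d$, so they have the same image. Hence $e^{\mathrm ik'\cdot x}=e^{\mathrm ik\cdot hx}$ defines an automorphism $h$. It preserves every $A$, so $h\in\mathcal H$.

The countable family (13) thus separates the $\mathcal H$-orbits and generates the $\mathcal H$-invariant Borel sets. So $U$ commutes with every bounded $\mathcal H$-invariant multiplier. Identify $L^2$ of the torus with $L^2(D)\otimes\mathbb C^{\mathcal H}$, where $D$ is a fundamental domain. Then $U$ commutes with $L^\infty(D)$, so it is a matrix of multiplication operators. Transforming back,
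$$U(x,y)=\sum_{h\in\mathcal H}b_h(x-hy),\qquad b_h\in\ell^2.$$

*Step 4: only one term survives.* Suppose that $b_h(z)\ne0$. Then
$$U(z+hy,y)=b_h(z)+\sum_{g\ne h}b_g(z+(h-g)y)$$
is nonzero off a thin set, because each $b_g$ tends to $0$ at infinity. As $U\zeta=\zeta'U$ and $\zeta_0$ is injective, $U(x,y)\ne0$ implies $\xi'(x)=\xi(y)$. So $\xi'(z+hy)=\xi(y)$ off a thin set. By (1), there is only one such pair $(h,z)$. Then $U(z+hy,y)=b_h(z)$ for every $y$, and $\xi\approx\xi'$. □

### 5.2. Construction of the operator

Take two copies of the model which have the same *two-sided* record and are conditionally independent given it.

Call a contraction $A$ on $\ell^2$, depending measurably on $(\xi,\xi')$, *covariant* if replacing $(\xi,\xi')$ by $(\tau_z\xi,\tau_{z'}\xi')$ changes $A(x,y)$ into $A(x+z,y+z)$. The next lemma is needed only for nonsymmetric walks. By symmetry, it also holds with the two sceneries exchanged.

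**LEMMA 11.** *If $A$ is covariant and $A^*A\ge AA^*$ a.s., then $A$ is a.s. normal.*

PROOF. Let $\pi_\omega$ be the conditional law of $\xi$ given $\chi=\omega$. The pairs $(\tau_{S_1}\xi,\theta\chi)$ and $(\xi,\chi)$ have the same law. So the conditional law of $(\xi,\tau_{S_1}\xi)$ couples $\pi_\omega$ with $\pi_{\theta\omega}$, for $\omega$ in an invariant set of full measure. For these $\omega$, the two measures agree on all translation-invariant Borel sets. The exceptional set is $M_\xi$-null for almost every $\xi$.

Let $\Psi(\xi,\xi')$ be bounded and unchanged by translations of $\xi'$. By ergodicity, $\omega\mapsto\pi_\omega(\Psi(\xi,\cdot))$ is $M_\xi$-a.e. constant. Its integral against $Q_x^\xi$ is thus independent of $x$. Changing variables from $\xi$ to $\tau_z\xi$ gives $\mathbb E\Psi(\tau_z\xi,\xi')=\mathbb E\Psi(\xi,\xi')$.

In particular, $\mathbb E|A(x,y)|^2$ depends only on $x-y$. So the diagonal entries of the nonnegative operator $A^*A-AA^*$ have mean zero, and the operator vanishes a.s. □

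**PROPOSITION 12.** *Under* (A) *and* (B), *in this coupling $\xi\approx\xi'$ a.s.*

PROOF. Let $i$ range over two disjoint copies of $\mathbb Z^d$. Let $Q_i$ be the law of the future record from $i$, on $\xi$ for the first copy and on $\xi'$ for the second. By Lemma 5, $M=\sum_iQ_i$ is a.s. $\sigma$-finite. Define
$$\mathcal R:L^2(M)\to\ell^2\oplus\ell^2,\qquad\mathcal R\varphi(i)=Q_i(\varphi).$$
This is a contraction by Jensen's inequality. Let $W$ be the closure of its range, and put $W=0$ if $M$ is not $\sigma$-finite.

Translating either scenery translates the corresponding coordinates of $W$. Also, $W$ is measurable in $(\xi,\xi')$. To see this, let $\Lambda$ be a convex combination of the $Q_i$ with fixed positive weights. The densities $q_i=dQ_i/d\Lambda$ are limits of ratios of cylinder probabilities. The measure $M$ is $\sigma$-finite exactly when $\sum_lq_l<\infty$ a.e., and then $\mathcal R\mathcal R^*$ has entries $\int q_iq_j(\sum_lq_l)^{-1}d\Lambda$.

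*$W$ is invariant.* Put $\mathbf P=P\oplus P$. For a function $g$ on $\mathcal C$, let $X_g$ be multiplication by $g(\xi)\oplus g(\xi')$. For a function $a$ on $\mathcal O$, the Markov property gives
$$\mathcal R\big(a(\omega_0)\varphi(\theta\omega)\big)=X_{Ka}\mathbf P\mathcal R\varphi.$$
The functions $a(\omega_0)\varphi(\theta\omega)$ span a dense subspace of $L^2(M)$, because $M$ is shift invariant and $\sigma$-finite. Every $g$ has the form $Ka$. So $W$ is the closed span of the vectors $X_g\mathbf P\mathcal R\varphi$. It is therefore invariant under $\mathbf P$ and under every $X_g$.

*$W$ is invariant under $\mathbf P^*$.* The restriction $A$ of a normal operator to an invariant subspace satisfies $A^*A\ge AA^*$. Equality holds exactly when the subspace is also invariant under the adjoint.

Apply this to $W_2=W\cap(0\oplus\ell^2)$. The restriction of $\mathbf P$, extended by zero on the rest of the second copy, is covariant for the second scenery. By Lemma 11, $W_2$ is $\mathbf P^*$-invariant. Hence $W_1=W\ominus W_2$ is $\mathbf P$-invariant.

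The first coordinate projection is injective on $W_1$. Its polar decomposition gives an isometry $J:W_1\to\ell^2$, and $J\mathbf PJ^*$ is covariant for the first scenery. By Lemma 11 again, $W_1$ is $\mathbf P^*$-invariant.

The orthogonal projection onto $W$ thus commutes with $\mathbf P$, $\mathbf P^*$ and $X_{\zeta_0}$. Its block $U$ from the first copy to the second commutes with $P,P^*$ and satisfies $U\zeta=\zeta'U$.

*$U$ is not zero.* By Proposition 6, $M_\xi=cM_{\xi'}$. By Lemma 5, choose a past event $B^-$ and a future event $B^+$ of finite positive measure. Put $u(x)=Q_x^\xi(B^-)$ and $u'(x)=Q_x^{\xi'}(B^-)$; both are summable. Past and future are independent given the scenery and $S_0$. So, for $(f,f')=\mathcal R\varphi$,
$$\langle f,u\rangle=M_\xi(1_{B^-}\varphi)=cM_{\xi'}(1_{B^-}\varphi)=c\langle f',u'\rangle.$$
The equality of the outer terms extends to all $(f,f')\in W$. If $U=0$, then $(f,0)\in W$ whenever $(f,f')\in W$, and so $\langle f,u\rangle=0$. By irreducibility, this is false for $(f,f')=\mathbf P^t\mathcal R1_{B^+}$ and a suitable $t$.

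Lemma 10 now applies. □

### 5.3. Conclusion

**PROOF OF THEOREM 1.** Assume (A) and (B). In Proposition 12, we may generate $\xi'$ as a Borel function of the two-sided record and an independent uniform variable. By Fubini's theorem, we can fix the value of that variable. This gives a Borel map $\mathcal A_2$ of the two-sided record with $\mathcal A_2(\chi)\approx\xi$ a.s. By translation invariance, for almost every $\xi$ we have $\mathcal A_2(\omega)\approx\xi$ for $M_\xi$-almost every $\omega$.

Now take two copies with the same *future* record, conditionally independent given it. By Proposition 6, $M_\xi$ and $M_{\xi'}$ are proportional. So $\xi\approx\mathcal A_2(\omega)\approx\xi'$ for some $\omega$. The same use of Fubini's theorem yields $\mathcal A$.

Conversely, let $S$ be transient. For $x\ne0$,
$$\mathbb P(S\text{ hits }x)\,\mathbb P(S\text{ hits }-x)\le\mathbb P(S\text{ returns to }0)<1.$$
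So, by Fatou's lemma, infinitely many sites are missed with positive probability. On this event the law of $\xi$, given the future walk and record, has no atoms. Equivalence classes are countable, so reconstruction is impossible. □

**PROOF OF COROLLARY 2.** Recoloring a given finite set in a given way produces a law absolutely continuous with respect to that of $\xi$. So, a.s., $\mathcal A$ succeeds on $\xi$ and on each of its countably many finite modifications $\eta$. By (1), $\eta\not\approx\xi$ when $\eta\ne\xi$. □

## 6. A recurrent walk for which the reconstruction fails

Now $d=1$, the two colors are equally likely, and observations are exact. Let $\xi^*$ be $\xi$ with the color at site $1$ changed. Let $\Delta(\mu,T)$ be the expected total variation distance between the laws of $(\chi_t)_{0\le t<T}$ on $\xi$ and on $\xi^*$.

For an integer $V\ge1$, let $\lambda_V$ be the law on $\mathbb Z$ proportional to $e^{-|x|/V}$. Its variance is at most $CV^2$. Since $0\le\hat\lambda_V(k)\le(1+cV^2k^2)^{-1}$ on $[-\pi,\pi]$, we have $|\lambda_V^{*i}|_\infty\le C/(V\sqrt i)$.

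The next lemma says that, after the first very long jump, the walk learns almost nothing more about site $1$ for a long time. The reason is that its visits there cannot be told apart from its visits to many similar places.

**LEMMA 13.** *For every step law $\mu$, every $\varepsilon\in(0,1)$ and all positive integers $b,T$,*
$$\limsup_{V\to\infty}\Delta\big((1-\varepsilon)\mu+\varepsilon\lambda_V,\ bV^2\big)\le\Delta(\mu,T)+(1-\varepsilon)^T.$$

PROOF. Cut the path at its $\lambda_V$-steps $U_1,U_2,\dots$. The pieces are $Y_i+\sigma_i$, $i\ge0$, where the $\sigma_i$ are i.i.d. paths from $0$ with a geometric number of $\mu$-steps. Here $Y_0=0$ and $Y_{i+1}=Y_i+\operatorname{end}(\sigma_i)+U_{i+1}$. It suffices to compare the lists of words read by the pieces $0,\dots,bV^2$.

Redefining $Y_1$ as $U_1$ changes their law by $o(1)$ in total variation, and makes piece $0$ independent of the rest. Piece $0$ contributes at most $\Delta(\mu,T)+(1-\varepsilon)^T$. We show that the other pieces contribute $o(1)$ for almost every $\xi$; bounded convergence then finishes the proof.

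We have $\sum_{1\le i\le bV^2}\mathbb P(Y_i=y)\le C\sqrt b$ for every $y$, and $Y_i$ is independent of $\sigma_i$. Let $|\sigma|$ be the number of sites of a piece. The expected number of pieces visiting a given site is then at most $C_1:=C\sqrt b\,\mathbb E|\sigma|$. Given $\delta>0$, choose $R$ with
$$C\sqrt b\,\mathbb E[|\sigma|;\operatorname{diam}\sigma>R]\le\delta.$$
Except with probability $\delta$, no piece of diameter greater than $R$ visits site $1$.

Fix $r\ge1$. Almost surely there are sites $y_{-r},\dots,y_r$, more than $2R$ apart and with $y_0=1$, with the following property. On $[y_j-R,y_j+R]$, the scenery copies $\xi|_{[1-R,1+R]}$ if $j>0$, and $\xi^*|_{[1-R,1+R]}$ if $j<0$. Let $D$ be the diameter of this set of sites. It does not depend on $V$.

Call a piece *special* if it has diameter at most $R$ and visits some $y_j$. This $j$ is unique, and we call it the label of the piece. The number $s$ of special pieces has mean at most $(2r+1)C_1$.

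Condition on everything except the labels: all the $\sigma_i$, which pieces are special, $Y_i$ for the nonspecial pieces, and $Y_i-y_j$ for the special ones. Every labeling remains possible. Two labelings differ in at most $2s$ jumps, each by at most $2D$. So the ratio of their probabilities is at most $e^{4sD/V}$. As $V\to\infty$, the labels are therefore independent and uniform, up to an error $o(1)$ in total variation.

Suppose that no nonspecial piece visits site $1$. Then, on both sceneries, the words are the same function of the conditioned data and of $s$ bits, which tell which of the two patterns each special piece sees. For uniform labels these bits are independent. Their mean is $(r+1)/(2r+1)$ on $\xi$ and $r/(2r+1)$ on $\xi^*$. By Pinsker's inequality, their laws are at distance at most $C\sqrt s/r$.

The upper limit of the contribution is thus at most $\delta+C\sqrt{C_1/r}$. Let $r\to\infty$, and then $\delta\to0$. □

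**PROOF OF THEOREM 3.** Start with $\mu_3=\delta_0$ and $V_3=1$, so that $\Delta(\mu_3,\cdot)=0$. Given $\mu_j$ and $V_j$, put
$$\varepsilon_j=\frac1{jV_j^2},\qquad T_j=j^2V_j^2,\qquad\mu_{j+1}=(1-\varepsilon_j)\mu_j+\varepsilon_j\lambda_{V_{j+1}}.$$
Since $(1-\varepsilon_j)^{T_j}\le e^{-j}$, Lemma 13 lets us choose $V_{j+1}\ge2V_j$ with
$$\Delta(\mu_{j+1},T_{j+1})\le\Delta(\mu_j,T_j)+2e^{-j}.$$
The $\mu_j$ converge in total variation to a symmetric law $\mu$ with full support, and $\mu\ge(1-2\varepsilon_j)\mu_j$.

The variance of $\mu_j$ is at most $CV_j^2$. By the Chebyshev and Cauchy–Schwarz inequalities, $\mu_j^{*2t}(0)=|\mu_j^{*t}|_2^2\ge c/(V_j\sqrt t)$. Hence
$$\sum_{t=1}^{jV_j^2}\mu^{*2t}(0)\ge c\sqrt j$$
for every $j$, and the walk is recurrent.

For each fixed $T$,
$$\Delta(\mu,T)=\lim_j\Delta(\mu_j,T)\le\sum_{j\ge3}2e^{-j}<\tfrac15.$$
Letting $T\to\infty$, the laws of the infinite records on $\xi$ and $\xi^*$ are not mutually singular, with probability at least $\frac45$. If a reconstruction map existed, it would succeed on both sceneries a.s., since they have the same law. By (1) they are a.s. inequivalent, so the two laws would be a.s. singular. This is a contradiction. □
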